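\documentclass[11pt]{article}
\usepackage{fullpage,times,amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\B}{\mathbf{B}}
\newcommand{\e}{\epsilon}
\newcommand{\bool}{\{0,1\}}
\newcommand{\pos}{\mathrm{pos}}
\newcommand{\err}{\mathrm{err}}
\newcommand{\MI}{\mathrm{I}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Sl}{\mathcal{S}}
\newcommand{\wh}[1]{\widehat{#1}}

\title{\Large Space Lower Bounds for Approximate Graph Coloring\\ in the Edge Arrival Model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In approximate graph coloring one must tell $q$-colorable graphs from graphs of chromatic number at least $k$. When the edges arrive in adversarial order, the case $q=2$ can be solved in a single pass with $O(n\log n)$ bits. For fixed $q\geq 3$, the known semi-streaming algorithms need $k$ to be about $\sqrt n$, while the known lower bounds stop at $k=2^{O(q)}$ [Assadi, Sundaresan and Yazdanyar, SODA'26]. It was open whether a semi-streaming algorithm can tell $3$-colorable graphs from graphs whose chromatic number is a large constant.

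We show that it cannot. For every constant $k$, a single pass algorithm that distinguishes $3$-colorable graphs from graphs containing a $k$-clique needs $n^{1+\Omega_k(1)}$ space, and semi-streaming algorithms fail even for $k=2^{\Omega(\sqrt{\log n/\log\log n})}$. For $5$-colorable graphs they fail for $k=n^{1/(\log\log n)^{1+o(1)}}$. The proof adapts the method by which Kapralov [SODA'21] glued together Ruzsa--Szemer\'edi gadgets for the matching problem. Each of our gadgets doubles a hidden clique, and all the gadgets together can be colored with a constant number of colors.
\end{abstract}

\section{Introduction}

A streaming algorithm for a graph problem reads the edges of an $n$-vertex graph once, in an order chosen by an adversary, and then answers from its memory. It is called \emph{semi-streaming} if it uses $n\log^{O(1)}n$ bits~\cite{FKMSZ05}. In this paper we study approximate graph coloring in this model. The input is promised to be either $q$-colorable or of chromatic number at least $k$, and the algorithm must decide which, with probability at least $2/3$.

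For $q=2$ a spanning forest suffices~\cite{FKMSZ05}, whereas testing $3$-colorability exactly takes $\Omega(n^2)$ space~\cite{ACKP21}. Assadi, Sundaresan and Yazdanyar~\cite{ASY26} asked how the space depends on $q$ and $k$ in general. They proved a lower bound of $n^{2-o(1)}$ for $k=2^{\Omega(q)}$ and $q\leq(\log n)^{1/2-o(1)}$, and a lower bound of $n^{1+\Omega(1/\log\log n)}$ for the same gap and $q$ up to $(\log n)^{1-o(1)}$. They also gave an algorithm with space $\widetilde O(n^2q^2/k^2)$, which for fixed $q$ is semi-streaming once $k\approx\sqrt n$. Recently Thoumi~\cite{Tho26} showed that $q=3$, $k=7$ can be solved in truly subquadratic space. So a constant gap does help, and nothing ruled out that a larger constant gap brings the space down to $n\log^{O(1)}n$. To our knowledge, every earlier lower bound against semi-streaming algorithms has $k$ bounded by a function of $q$.

We remove this restriction. Our main results are the following two theorems. Logarithms are to base $2$, and $\log^*$ is the iterated logarithm.

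\begin{theorem}\label{thm:three}
There is an absolute constant $c>0$ such that the following holds. Let $k\geq16$, let $\e=\frac1{\log k\cdot\log\log k}$, and suppose that $k\leq n^{c\e}$. Any single pass streaming algorithm that distinguishes, with probability at least $2/3$, between $n$-vertex graphs that are $3$-colorable and those that contain a $k$-clique must use at least $n^{1+c\e}$ bits of space.
\end{theorem}

\begin{theorem}\label{thm:five}
Theorem~\ref{thm:three} holds with $5$-colorable graphs in place of $3$-colorable ones and with
$$\e=\frac1{\log\log k\cdot(\log^*k)^2}.$$
\end{theorem}

Theorem~\ref{thm:three} settles the semi-streaming complexity of approximate coloring for all constant parameters. In both theorems the space bound is at least $nk$, and taking $k$ as large as allowed gives the last two items below.

\begin{corollary}\label{cor:main}
\begin{description}
\item[(1)] For constants $k>q\geq2$, a single pass semi-streaming algorithm can distinguish $\chi\leq q$ from $\chi\geq k$ if and only if $q=2$.
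\item[(2)] No such algorithm distinguishes $\chi\leq3$ from $\chi\geq k$, for some $k=2^{\Omega(\sqrt{\log n/\log\log n})}$.
\item[(3)] No such algorithm distinguishes $\chi\leq5$ from $\chi\geq k$, for some $k=n^{\Omega(1/(\log\log n\cdot(\log^*n)^2))}$.
\end{description}
\end{corollary}

Item {\bf (3)} reaches a gap $k=2^{(\log n)^{1-o(1)}}$ with five colors, where~\cite{ASY26} use $(\log n)^{1-o(1)}$ colors. Theorem~\ref{thm:five} also separates adversarial from random order for fixed $q$. In random order, $\widetilde O(n^{1+1/t})$ space handles a gap $k=q^{O(t)}$~\cite{ASY26}. In adversarial order, with $q=5$, the same space requires $\log\log k\geq t^{1-o(1)}$. We do not determine the exact threshold for growing $k$. In particular, it remains open whether a semi-streaming algorithm can distinguish $\chi\leq3$ from $\chi\geq n^{0.01}$.

\subsection{Related Work}

Much of the work on streaming coloring concerns palettes whose size is tied to the maximum degree or the degeneracy~\cite{ACK19,BCG20}. For small palettes, Cormode, Dark and Konrad~\cite{CDK19} proved a quadratic lower bound for $k=\Omega(q^2)$, and Thoumi~\cite{Tho26} obtained such a bound for $k=(q-1)^2$. The work closest to ours is~\cite{ASY26}. The plan of multiplying the chromatic number over a sequence of rounds comes from that paper, where the number of colors $q$ grows with the number of rounds.

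Our gadgets descend from the Ruzsa--Szemer\'edi graphs of~\cite{FLNRRS02}, which were brought to streaming matching in~\cite{GKK12,Kap13}. We take from Kapralov~\cite{Kap21} the idea of placing many such gadgets in one cube and gluing them together without disturbing the coordinates on which later gadgets depend. Assadi, Jiang and Xiang~\cite{AJX26a,AJX26b} have since recast that approach and proved that greedy is optimal for semi-streaming matching. None of their results is needed here. We also use the color reduction of Cole and Vishkin~\cite{CV86} (see also~\cite{Lin92}), and a conditional information argument in the style of~\cite{BJKS04}. All of these ingredients are proved below in the form that we need.

\section{Technical overview}

\paragraph{Doubling a hidden clique.} The stream has $L=\lceil\log k\rceil$ rounds. At the start of round $\ell$, some of the vertices are grouped into disjoint \emph{clusters} of size $2^{\ell-1}$. The algorithm is shown complete bipartite graphs between many pairs of clusters. Afterwards some pairs of clusters are merged, and the clusters that are not merged leave the process. In a {\sc No} instance, no merged pair was joined by edges. In a {\sc Yes} instance, all the pairs that make up one final cluster were joined, so this cluster is a $2^L$-clique. The algorithm does not know in advance which pairs will merge, and it cannot remember all of them. The difficulty is to color the {\sc No} instance, in which every round contributes a dense graph.

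\paragraph{The geometric gadget.} As in~\cite{Kap21}, each cluster has a position $x$ in a cube. Round $\ell$ joins clusters at positions $x$ and $x+u$, where $u$ ranges over a large family $\B^\ell$ of nearly orthogonal vectors. A random \emph{special direction} $J^\ell\in\B^\ell$ determines the pairs that merge. The phase $\langle x,J^\ell\rangle$, modulo a suitable period, moves by half a period along $J^\ell$ and hardly moves along any other direction. It therefore separates the merging pairs from the decoys.

\paragraph{Gluing the gadgets.} Only clusters with phase near zero may merge. An auxiliary offset coordinate ensures that exactly one merged cluster is formed at each position, so the merged clusters again fill a cube. This plays the part of the densifying map of~\cite{Kap21}. Our gluing map acts on positions by translation, so the later phases of two joined clusters stay close, however many rounds follow.

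\paragraph{Coloring the \textsc{No} instance.} We record the $L$ phases of a vertex in a \emph{profile} $z\in[0,1]^L$. After one independent set is removed, every edge has a simple description: one endpoint's profile is obtained from the other's by erasing the first nonzero entry, which is close to $1$, and perturbing the later entries.

If different rounds use disjoint coordinates, there is no perturbation, and the parity of the number of large entries is a $2$-coloring. This gives Theorem~\ref{thm:three}. The dimension is then proportional to $L$, which limits $L$ to about $\sqrt{\log n}$.

For Theorem~\ref{thm:five} all rounds share the same coordinates, so each of the $L$ entries may be perturbed. We replace parity by a smoothed count of the large entries. A count that runs over all of them would accumulate too much error. We therefore stop counting after $O(\log^*L)$ entries, at a place chosen consistently by Cole--Vishkin color reduction. This yields a $4$-coloring that tolerates perturbations of size $\Omega(1/\log^*L)$.

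\paragraph{Organization.} Section~\ref{sec:gadgets} defines the gadgets and the gluing maps. Section~\ref{sec:profile} introduces the profile map, and Section~\ref{sec:coloring} uses it to color the graph. Section~\ref{sec:main} defines the input distribution and proves the theorems. Two standard constructions are deferred to the appendix.

\section{Basic gadgets and the gluing map $\tau$}\label{sec:gadgets}

\subsection{Notation and parameter setting}

We write $[a]=\{0,1,\ldots,a-1\}$. For a real $\phi$, we write $\|\phi\|$ for its distance to the nearest integer. The construction depends on positive integers $L,m,d,w,t$ and $K\geq9$, and on sets $\B^1,\ldots,\B^L\subseteq\bool^d$ with the following properties.
\begin{description}
\item[(p0)] The sets $\B^\ell$ are pairwise disjoint, and each consists of $t$ vectors of Hamming weight $w$.
\item[(p1)] $\langle u,u'\rangle\leq w/K$ for all distinct $u,u'\in\B^1\cup\ldots\cup\B^L$.
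\end{description}
For Theorem~\ref{thm:three} we also require
\begin{description}
\item[(p2)] $\langle u,u'\rangle=0$ whenever $u\in\B^\ell$ and $u'\in\B^{\ell'}$ with $\ell\neq\ell'$.
\end{description}
The vectors come from the next lemma, which is proved in Appendix~\ref{app:code}. The values of the parameters are chosen in Section~\ref{sec:final}.

\begin{lemma}[Nearly orthogonal vectors]\label{lm:code}
For all integers $K\geq2$ and $\lambda\geq1$ there are $2^\lambda$ vectors in $\bool^{6K^2\lambda}$ of Hamming weight $K\lambda$ whose pairwise dot products are at most $\lambda$.
\end{lemma}

\subsection{Basic gadgets}

Let $\Sigma=\bool\times[8]\times\bool\times\bool$, so that $|\Sigma|=64$. In a symbol $(b,y,i,c)\in\Sigma$ we call $b$ the \emph{side} and $y$ the \emph{offset}. For $\ell=0,\ldots,L$, the set of \emph{nodes of level $\ell$} is
$$V^\ell=[m+L-\ell]^d\times\Sigma^{L-\ell}.$$
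We write such a node as $(x,\sigma)$, where $x$ is its \emph{position} and $\sigma=(\sigma_{\ell+1},\ldots,\sigma_L)$. The vertex set of our graphs is $V^0$, and $V^L=[m]^d$. For a vertex $v$, we denote its position by $x(v)$, and the side and offset of its $j$-th symbol by $b_j(v)$ and $y_j(v)$.

For $u\in\bool^d$ and $x\in\mathbb Z^d$, let $y_u(x)$ be the unique $y\in[8]$ such that
\begin{equation}\label{eq:offset}
\frac{\langle x,u\rangle}{2w}+\frac y8\in\Big[0,\frac18\Big)\pmod1.
\end{equation}

\begin{definition}[Slots and links]\label{def:link}
For $1\leq\ell\leq L$, the set of \emph{slots} of round $\ell$ is $\Sl^\ell=\B^\ell\times V^\ell$. A slot $(u,(x,\sigma))$ has four \emph{links}, indexed by $(i,c)\in\bool^2$. The link $(i,c)$ is the pair of nodes of level $\ell-1$
$$\big(x,\ (0,y_u(x),i,c),\ \sigma\big)\qquad\text{and}\qquad\big(x+u,\ (1,y_u(x),i,c),\ \sigma\big),$$
called its \emph{left} and \emph{right} node. We call $u$ the \emph{direction} of the link.
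\end{definition}

Both nodes lie in $V^{\ell-1}$, since $u\in\bool^d$ and the cube of level $\ell-1$ is longer by one.

\begin{claim}\label{cl:matching}
For every $u\in\B^\ell$, each node of level $\ell-1$ lies in at most one link of direction $u$.
\end{claim}
\begin{proof}
If the node is $(x',(b,y,i,c),\sigma)$, then the link must be link $(i,c)$ of the slot $(u,(x'-bu,\sigma))$.
\end{proof}

\subsection{Maps $\tau^\ell$ identifying the basic gadgets}

Fix, for every round $\ell$, a \emph{special direction} $J^\ell\in\B^\ell$. For every $a\in V^\ell$ fix one link of the slot $(J^\ell,a)$, called the \emph{selected link} of $a$. These choices are arbitrary until Section~\ref{sec:main}.

\begin{definition}[Gluing map and clusters]
The map $\tau^\ell:V^\ell\times\bool\to V^{\ell-1}$ sends $(a,0)$ to the left node and $(a,1)$ to the right node of the selected link of $a$. The \emph{cluster} of a node is the set of vertices defined by $C(v)=\{v\}$ for $v\in V^0$, and
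$$C(a)=C(\tau^\ell(a,0))\cup C(\tau^\ell(a,1))\qquad\text{for }a\in V^\ell,\ \ell\geq1.$$
\end{definition}

By Claim~\ref{cl:matching}, $\tau^\ell$ is injective. By induction, the clusters of level $\ell$ are pairwise disjoint and have size $2^\ell$. Also by induction, if $v\in C((x,\sigma))$ with $(x,\sigma)\in V^\ell$, then the last $L-\ell$ symbols of $v$ are $\sigma$.

\begin{definition}[Edges]
The \emph{edges of a link} are all the pairs $\{v,v'\}$ with $v$ in the cluster of its left node and $v'$ in the cluster of its right node. The \emph{host graph} $\wh G$ has vertex set $V^0$ and contains the edges of all the links, in all rounds, except for the selected links.
\end{definition}

Distinct links have disjoint edge sets. Indeed, the round of an edge is the last index at which the symbols of its endpoints differ, and distinct links of one round are distinct pairs of nodes.

\section{The profile map and its properties}\label{sec:profile}

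Define $\psi:\mathbb R\to[0,1]$ by $\psi(\phi)=\min\{1,\max\{0,4\|\phi\|-\frac12\}\}$. This function has period $1$ and is $4$-Lipschitz. It vanishes on $[0,\frac18)$. Since $\|\phi-\frac12\|=\frac12-\|\phi\|$, it satisfies $\psi(\phi-\frac12)=1-\psi(\phi)$.

\begin{definition}[Profile and exit round]
For a vertex $v$ let
$$\pos_\ell(v)=x(v)-\sum_{j=1}^{\ell}b_j(v)J^j,\qquad \phi_\ell(v)=\frac{\langle\pos_\ell(v),J^\ell\rangle}{2w}+\frac{y_\ell(v)}8,\qquad z_\ell(v)=\psi(\phi_\ell(v)).$$
Here $\pos_\ell$ is defined for $0\leq\ell\leq L$, and the other two for $1\leq\ell\leq L$. The \emph{profile} of $v$ is $z(v)=(z_1(v),\ldots,z_L(v))$. The \emph{exit round} $\rho(v)$ is the least $\ell\geq1$ such that $v$ is in no cluster of level $\ell$. If there is no such $\ell$, then $\rho(v)=L+1$.
\end{definition}

\begin{claim}\label{cl:pos}
If $v\in C((x,\sigma))$ with $(x,\sigma)\in V^\ell$, then $\pos_\ell(v)=x$. Moreover, every vertex $v$ satisfies $z_j(v)=0$ for all $j<\rho(v)$.
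\end{claim}
\begin{proof}
We prove the first statement by induction; it is trivial for $\ell=0$. Let $a=(x,\sigma)$ and $v\in C(\tau^\ell(a,b))$. The node $\tau^\ell(a,b)$ has position $x+bJ^\ell$, and its first symbol has side $b$ and offset $y_{J^\ell}(x)$. Hence $\pos_{\ell-1}(v)=x+bJ^\ell$ and $b_\ell(v)=b$, so $\pos_\ell(v)=x$. Also $y_\ell(v)=y_{J^\ell}(x)$, so $z_\ell(v)=0$ by~\eqref{eq:offset}. This proves the second statement as well.
\end{proof}

Let $\eta=2/K$, and note that $\eta<1/4$.

\begin{lemma}[Profiles along an edge]\label{lm:edge}
Let $\{v,v'\}$ be an edge of $\wh G$ from a link of round $\ell$, with $v$ on the left. Then $b_\ell(v)=0$, $b_\ell(v')=1$ and $\rho(v),\rho(v')\geq\ell$. Furthermore:
\begin{description}
\item[(1)] $|z_j(v)-z_j(v')|\leq\eta$ for all $j>\ell$. Under {\bf (p2)}, $z_j(v)=z_j(v')$ for all $j>\ell$.
\item[(2)] If the direction of the link is not $J^\ell$, then $|z_\ell(v)+z_\ell(v')-1|\leq\eta$.
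\item[(3)] If the direction of the link is $J^\ell$, then $\rho(v)=\rho(v')=\ell$ and $z_\ell(v)=0$.
\end{description}
\end{lemma}
\begin{proof}
Let the slot be $(u,(x,\sigma))$. Both endpoints lie in clusters of level $\ell-1$, and hence in clusters of all lower levels. Together with Definition~\ref{def:link}, this gives the first assertion. By Claim~\ref{cl:pos}, $\pos_\ell(v)=x$ and $\pos_\ell(v')=x+u-J^\ell$. The two vertices have the same symbols after the $\ell$-th, and the same $\ell$-th offset. Therefore, for every $j\geq\ell$,
\begin{equation}\label{eq:shift}
\phi_j(v')-\phi_j(v)=\frac{\langle u,J^j\rangle-\langle J^\ell,J^j\rangle}{2w}.
\end{equation}
For $j>\ell$, both dot products lie in $[0,w/K]$ by {\bf (p0)} and {\bf (p1)}, and both vanish under {\bf (p2)}. As $\psi$ is $4$-Lipschitz, {\bf (1)} follows. For $j=\ell$ and $u\neq J^\ell$, the right hand side of~\eqref{eq:shift} is within $\frac1{2K}$ of $-\frac12$. Now $\psi(\phi-\frac12)=1-\psi(\phi)$ gives {\bf (2)}.

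Finally, suppose that $u=J^\ell$. The link is not selected, so by Claim~\ref{cl:matching} neither of its nodes is in the image of $\tau^\ell$. The clusters of level $\ell-1$ are disjoint, so $\rho(v)=\rho(v')=\ell$. Also $z_\ell(v)=0$ by~\eqref{eq:offset}.
\end{proof}

\begin{definition}[Erasure]\label{def:erasure}
Let $z,z'\in[0,1]^L$. We say that $z'$ is a \emph{$\gamma$-erasure of $z$ at index $\ell$} if
$$z_j=z'_j=0\ \text{ for }j<\ell,\qquad z_\ell\geq1-\gamma,\qquad z'_\ell\leq\gamma,\qquad|z_j-z'_j|\leq\gamma\ \text{ for }j>\ell.$$
\end{definition}

\begin{lemma}[Key structural property]\label{lm:structure}
The set
$$U=\{v\in V^0:\ \rho(v)\leq L,\ \ b_{\rho(v)}(v)=0,\ \ z_{\rho(v)}(v)<1-\eta\}$$
is independent in $\wh G$. For every edge of round $\ell$ in $\wh G-U$, the profile of one endpoint is a $2\eta$-erasure at index $\ell$ of the profile of the other.
\end{lemma}
\begin{proof}
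Let $\{v,v'\}$ be an edge of round $\ell$, with $v$ on the left.

Suppose that $v'\in U$. Since $b_\ell(v')=1$, we have $\rho(v')>\ell$, and so $z_\ell(v')=0$. Case {\bf (3)} of Lemma~\ref{lm:edge} is then impossible, and case {\bf (2)} gives $z_\ell(v)\geq1-\eta$. By Claim~\ref{cl:pos} this forces $\rho(v)=\ell$, and hence $v\notin U$. Thus $U$ is independent.

Now suppose that $v\notin U$. Case {\bf (3)} would put $v$ in $U$, so case {\bf (2)} applies. If $\rho(v)>\ell$, then $z_\ell(v)=0$ and $z_\ell(v')\geq1-\eta$. If $\rho(v)=\ell$, then $z_\ell(v)\geq1-\eta$ because $v\notin U$, and so $z_\ell(v')\leq2\eta$. In both cases the entries before $\ell$ vanish by Claim~\ref{cl:pos}, and the entries after $\ell$ are within $\eta$ of each other by Lemma~\ref{lm:edge}, {\bf (1)}.
\end{proof}

\section{Coloring the host graph}\label{sec:coloring}

Call an index $j$ \emph{large} for $z\in[0,1]^L$ if $z_j\geq1/2$.

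\subsection{Warm-up: orthogonal gadgets}

\begin{lemma}\label{lm:three}
Under {\bf (p2)}, the graph $\wh G$ is $3$-colorable.
\end{lemma}
\begin{proof}
Give $U$ one color. Color every other vertex by the parity of the number of large indices in its profile. Consider an edge of round $\ell$ in $\wh G-U$. By Lemma~\ref{lm:structure} and Lemma~\ref{lm:edge}, {\bf (1)}, the two profiles agree outside index $\ell$. Since $2\eta<1/2$, the index $\ell$ is large for exactly one of them.
\end{proof}

\subsection{Key lemma: insensitivity to small perturbations}

We need a consistent way to cut increasing sequences into short pieces. The next lemma provides one, and is proved in Appendix~\ref{app:marks}. All sequences in it are strictly increasing, with entries in $\{1,\ldots,L\}$.

\begin{lemma}[Marked tuples]\label{lm:marks}
For every $L\geq4$ there are an integer $r=r(L)\geq3$ with $r=O(\log^*L)$, and a set of sequences of length $r$, called \emph{marked}, with the following properties.
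\begin{description}
\item[(1)] There is no sequence $(p_1,\ldots,p_{r+1})$ for which both $(p_1,\ldots,p_r)$ and $(p_2,\ldots,p_{r+1})$ are marked.
\item[(2)] Call a sequence \emph{free} if no $r$ consecutive entries of it form a marked sequence. Every free sequence has length at most $r+8$.
\end{description}
\end{lemma}

\begin{lemma}\label{lm:four}
Let $L\geq4$, $r=r(L)$ and $\gamma\leq\frac1{12(r+9)}$. There is a $4$-coloring of $[0,1]^L$ in which $z$ and $z'$ have different colors whenever $z'$ is a $\gamma$-erasure of $z$.
\end{lemma}
\begin{proof}
For $z\in[0,1]^L$, let $p_1(z)<p_2(z)<\ldots$ be its large indices, and let $\err_j(z)=\min\{z_j,1-z_j\}$. For $i\geq1$ define the weight
$$W_i(z)=\max\Big\{0,\ 1-4\max_{j\leq p_i(z)}\err_j(z)\Big\}$$
if $p_i(z)$ exists, and $W_i(z)=0$ otherwise. The weights are nonincreasing in $i$. Throughout the proof, $z'$ is a $\gamma$-erasure of $z$ at index $\ell$.

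\paragraph{Step 1: an erasure shifts the weights by one place.} We have $p_1(z)=\ell$ and $W_1(z)\geq1-4\gamma$, and every large index of $z'$ exceeds $\ell$. We claim that for every $i\geq1$:
\begin{description}
\item[(a)] if $W_{i+1}(z)>0$ or $W_i(z')>0$, then $p_{j+1}(z)$ and $p_j(z')$ exist and are equal for $j=1,\ldots,i$;
\item[(b)] $|W_{i+1}(z)-W_i(z')|\leq4\gamma$.
\end{description}
Suppose that $W_i(z')>0$, and let $p=p_i(z')$. Then $\err_j(z')<1/4$ for all $j\leq p$. Since $\gamma\leq1/4$, an index $j$ with $\ell<j\leq p$ is large for $z$ if and only if it is large for $z'$. This gives {\bf (a)}. If $W_{i+1}(z)>0$, the same argument applies with $p=p_{i+1}(z)$ and the roles of $z$ and $z'$ exchanged.

Item {\bf (b)} is trivial if both weights vanish. Otherwise, by {\bf (a)}, the two weights are defined by maxima over the same set of indices. By Definition~\ref{def:erasure}, $|\err_j(z)-\err_j(z')|\leq\gamma$ for every $j$, including $j=\ell$. This gives {\bf (b)}.

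\paragraph{Step 2: the fourth color.} Let $M$ be the set of all $z$ such that $W_r(z)>0$ and $(p_1(z),\ldots,p_r(z))$ is marked. The points $z$ and $z'$ cannot both be in $M$. If they were, then by {\bf (a)} with $i=r$, both $(p_1(z),\ldots,p_r(z))$ and $(p_2(z),\ldots,p_{r+1}(z))$ would be marked, contrary to Lemma~\ref{lm:marks}, {\bf (1)}. We give $M$ a color of its own.

\paragraph{Step 3: a height function.} Let $F(z)$ be the set of all $i\geq1$ for which $(p_1(z),\ldots,p_i(z))$ exists and is free. By Lemma~\ref{lm:marks}, {\bf (2)}, $|F(z)|\leq r+8$. Define
$$h(z)=\sum_{i\in F(z)}W_i(z).$$
We claim that if $z\notin M$, then
\begin{equation}\label{eq:height}
h(z)=W_1(z)+\sum_{i\in F(z')}W_{i+1}(z).
\end{equation}
We have $1\in F(z)$ because $r\geq3$. It remains to show that for every $i\geq1$ with $W_{i+1}(z)>0$, we have $i+1\in F(z)$ if and only if $i\in F(z')$. By {\bf (a)}, the sequence $(p_1(z),\ldots,p_{i+1}(z))$ consists of $\ell$ followed by $(p_1(z'),\ldots,p_i(z'))$. The only block of $r$ consecutive entries that it can have in addition to those of the shorter sequence is $(p_1(z),\ldots,p_r(z))$, and this requires $i+1\geq r$. In that case $W_r(z)\geq W_{i+1}(z)>0$, so the block is not marked, because $z\notin M$. This proves~\eqref{eq:height}.

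Combining~\eqref{eq:height} with Step~1, we get for $z\notin M$
$$|h(z)-h(z')-1|\leq4\gamma\,(1+|F(z')|)\leq4\gamma(r+9)\leq\frac13.$$
Color each $z\notin M$ by $\lfloor\frac32h(z)\rfloor\bmod3$. If $z,z'\notin M$, then $\frac32h(z)-\frac32h(z')\in[1,2]$. The two integer parts therefore differ by $1$ or $2$, and the colors are different.
\end{proof}

\begin{corollary}\label{cor:five}
If $L\geq4$ and $K\geq48(r(L)+9)$, then $\wh G$ is $5$-colorable.
\end{corollary}
\begin{proof}
Give $U$ one color. Color the other vertices by applying Lemma~\ref{lm:four}, with $\gamma=2\eta=4/K$, to their profiles. This coloring is proper by Lemma~\ref{lm:structure}.
\end{proof}

\section{Proof of the main theorems}\label{sec:main}

\subsection{Input distribution on graphs}

We sample the following independently and uniformly at random:
\begin{itemize}
\item for every round $\ell$, the special direction $J^\ell\in\B^\ell$;
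\item for every round $\ell$ and every slot $e\in\Sl^\ell$, three bits $R_e$, $A_{e,0}$ and $A_{e,1}$;
\item a node $x^*\in V^L$.
\end{itemize}
We call $J^\ell$ and the bits of the slots in $\Sl^\ell$ the \emph{variables of round $\ell$}. The selected link of $a\in V^\ell$ is the link $(R_e,A_{e,R_e})$ of the slot $e=(J^\ell,a)$. Thus $\tau^\ell$ depends only on the variables of round $\ell$.

For $x\in V^L$ let $T^L(x)=\{x\}$ and $T^{\ell-1}(x)=\tau^\ell(T^\ell(x)\times\bool)$. The sets $T^\ell(x)$ depend only on the variables of the rounds after $\ell$. They are disjoint for distinct $x$, because the gluing maps are injective. The \emph{planted slots} of round $\ell$ are the slots $(J^\ell,a)$ with $a\in T^\ell(x^*)$.

\begin{definition}[The distributions $\D_0,\ldots,\D_L$]
In $\D_h$, for every slot $e\in\Sl^\ell$ and every $i\in\bool$, let
$$\beta_{e,i}=\begin{cases}A_{e,i}&\text{if $\ell>h$, the slot $e$ is planted, and $i=R_e$,}\\ 1-A_{e,i}&\text{otherwise.}\end{cases}$$
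The graph consists of the edges of the link $(i,\beta_{e,i})$ of $e$, for all $e$ and $i$. The rounds appear in the stream in the order $1,\ldots,L$, and the edges of each round appear in lexicographic order.
\end{definition}

The {\sc No} distribution is $\D_L$, and the {\sc Yes} distribution is $\D_0$. No edge appears twice in the stream.

\subsection{Upper and lower bounds on the chromatic number}

\begin{lemma}\label{lm:gap}
Every graph drawn from $\D_L$ is a subgraph of its host graph $\wh G$. Every graph drawn from $\D_0$ contains a clique of size $2^L$.
\end{lemma}
\begin{proof}
In $\D_L$ we have $\beta_{e,R_e}\neq A_{e,R_e}$ for every slot $e$, so no selected link is inserted. In $\D_0$ the selected link of every $a\in T^\ell(x^*)$ is inserted, for every $\ell\geq1$. By induction on $\ell$, the cluster of each such $a$ is a clique. In particular, $C(x^*)$ is a clique.
\end{proof}

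\subsection{Lower bounding the space usage}

We write $H$ for entropy and $\MI$ for mutual information, both in bits. The next lemma concerns an observer who holds a short summary of some pairs of bits and is then shown one random bit from each pair. It says that the observer does not notice if a random block of the revealed bits is flipped.

\begin{lemma}\label{lm:flip}
Let $S_1,\ldots,S_N$ be disjoint subsets of a finite set $\Sl$. Let $\beta\in\bool^{\Sl\times\bool}$, $R\in\bool^{\Sl}$ and $G\in\{1,\ldots,N\}$ be independent and uniform. Let $Y_e=\beta_{e,R_e}$ for $e\in\Sl$, and let $\Pi$ be a function of $\beta$ with values in $\bool^s$. Then the total variation distance between
$$(\Pi,R,G,Y)\qquad\text{and}\qquad(\Pi,R,G,Y\oplus\mathbf1_{S_G})$$
is at most $\sqrt{2s/N}$.
\end{lemma}
\begin{proof}
Let $Z_e=\beta_{e,1-R_e}$. The strings $R$, $Y$ and $Z$ are independent and uniform. The blocks $Z_{S_g}$ are therefore independent given $(Y,R)$, and so
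\begin{equation}\label{eq:sum}
s\geq\MI(\Pi;Z\mid Y,R)\geq\sum_{g=1}^N\MI(\Pi;Z_{S_g}\mid Y,R).
\end{equation}
Fix $g$, let $S=S_g$ and let $\bar S=\Sl\setminus S$. We have
$$\MI(\Pi;Z_S\mid Y,R)=|S|-H(Z_S\mid\Pi,Y,R)\geq|S|-H(Z_S\mid\Pi,Y_{\bar S},R)=|S|-H(Y_S\mid\Pi,Y_{\bar S},R)=:\kappa_g.$$
For the last equality, note that replacing $R$ by $R\oplus\mathbf1_S$ preserves the law of $(\beta,R)$, exchanges $Y_S$ with $Z_S$, and leaves $\Pi$ and $Y_{\bar S}$ unchanged. By~\eqref{eq:sum}, $\sum_g\kappa_g\leq s$.

The number $\kappa_g$ is the relative entropy of the law of $(\Pi,R,Y)$ with respect to the law obtained by replacing $Y_S$ with fresh uniform bits. By Pinsker's inequality, these two laws are at distance at most $\sqrt{\kappa_g/2}$. The second law is invariant under flipping $Y_S$. Hence $(\Pi,R,Y)$ and $(\Pi,R,Y\oplus\mathbf1_S)$ are at distance at most $2\sqrt{\kappa_g/2}=\sqrt{2\kappa_g}$. The lemma follows by averaging over $g$ and using the concavity of the square root.
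\end{proof}

\begin{lemma}\label{lm:space}
If the acceptance probabilities of a single pass algorithm with $s$ bits of space on $\D_0$ and on $\D_L$ differ by at least $1/3$, then $s\geq\frac{t\,m^d}{18L^2}$.
\end{lemma}
\begin{proof}
Let $N=t\,m^d$. It suffices to show that for each $\ell=1,\ldots,L$ the acceptance probabilities on $\D_\ell$ and $\D_{\ell-1}$ differ by at most $\sqrt{2s/N}$. Indeed, we then have $1/3\leq L\sqrt{2s/N}$.

Fix the random bits of the algorithm and the variables of all rounds other than $\ell$. In both distributions nothing is planted before round $\ell$. The stream before round $\ell$ is therefore fixed, and so are the clusters of level $\ell-1$. The sets $T^\ell(x)$ are fixed as well. Hence
$$S_{(u,x)}=\{(u,a):a\in T^\ell(x)\},\qquad(u,x)\in\B^\ell\times V^L,$$
are $N$ fixed disjoint subsets of $\Sl^\ell$. The index $G=(J^\ell,x^*)$ is uniform, and $S_G$ is the set of planted slots of round $\ell$.

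Let $\beta$, $R$ and $A$ denote the bits of round $\ell$. For each value of $(R,G)$, the string $\beta$ is obtained from $A$ by flipping a fixed set of bits. So in both distributions $\beta$ is uniform and independent of $(R,G)$. The memory state $\Pi$ at the end of round $\ell$ is a function of $\beta$, and it is the same function in both distributions.

Let $Y'_e=1-A_{e,R_e}$. The triple $(R,G,Y')$ determines $J^\ell$, the selected links of round $\ell$, and $x^*$. It therefore determines the stream after round $\ell$, in the same way in both distributions. So the output of the algorithm is one fixed function of $(\Pi,R,G,Y')$. In the notation of Lemma~\ref{lm:flip}, we have $Y'=Y$ in $\D_\ell$ and $Y'=Y\oplus\mathbf1_{S_G}$ in $\D_{\ell-1}$. Applying that lemma and averaging over the fixed variables gives the required bound.
\end{proof}

\subsection{Proof of Theorems~\ref{thm:three} and~\ref{thm:five}}\label{sec:final}

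Let $L=\lceil\log k\rceil\geq4$. Set
\begin{align*}
K&=9, & D&=6K^2L &&\text{for Theorem~\ref{thm:three},}\\
K&=48(r(L)+9), & D&=6K^2 &&\text{for Theorem~\ref{thm:five}.}
\end{align*}
In both cases let $m_0=4(L+1)D$ and $\Lambda=(m_0+L)^D$. In the first case $\log\Lambda=O(L\log L)$, and in the second case $\log\Lambda=O((\log^*L)^2\log L)$. So there is an absolute constant $C\geq1$ such that $\log\Lambda\leq C/\e$, where $\e\leq1$ is as in the respective theorem.

Take $c=\frac1{200C}$, and suppose that $k\leq n^{c\e}$. Let $Q=n^{1/(2\log\Lambda)}$. Then
\begin{equation}\label{eq:q}
Q\geq n^{100c\e}\geq k^{100}\qquad\text{and}\qquad64^L\leq64k^6\leq k^8\leq\sqrt n.
\end{equation}

\paragraph{Choosing the vectors.} Let $\lambda=\lfloor\log Q\rfloor$, $d=D\lambda$, $w=K\lambda$ and $t=\lfloor2^\lambda/L\rfloor$. By~\eqref{eq:q} we have $2^\lambda\geq Q/2\geq L$, and so $t\geq2^\lambda/(2L)$.

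For Theorem~\ref{thm:three}, split the $d$ coordinates into $L$ blocks of size $6K^2\lambda$. Let $\B^\ell$ consist of $t$ vectors from Lemma~\ref{lm:code}, supported on the $\ell$-th block. Then {\bf (p0)}, {\bf (p1)} and {\bf (p2)} hold. For Theorem~\ref{thm:five}, take $Lt$ vectors from Lemma~\ref{lm:code} and divide them equally among the sets $\B^\ell$. Then {\bf (p0)} and {\bf (p1)} hold.

\paragraph{Choosing the cube.} Let $m$ be the largest integer such that $|V^0|=64^L(m+L)^d\leq n$. We pad the graph to $n$ vertices with isolated ones. Since $(m_0+L)^d=\Lambda^\lambda\leq\sqrt n$ and $64^L\leq\sqrt n$, we have $m\geq m_0$. By the maximality of $m$,
\begin{equation}\label{eq:n}
n<64^L(m+L+1)^d\leq64^Lm^d\exp\Big(\frac{(L+1)d}{m_0}\Big)=64^Lm^de^{\lambda/4}\leq64^Lm^d\,2^{\lambda/2}.
\end{equation}

\paragraph{Putting it together.} By Lemma~\ref{lm:gap}, every graph from $\D_0$ contains a $k$-clique, and every graph from $\D_L$ is a subgraph of $\wh G$. The graph $\wh G$ is $3$-colorable in the first setting by Lemma~\ref{lm:three}, and $5$-colorable in the second by Corollary~\ref{cor:five}. An algorithm that is correct with probability at least $2/3$ therefore satisfies the hypothesis of Lemma~\ref{lm:space}. Using~\eqref{eq:n} and then~\eqref{eq:q}, its space is at least
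$$\frac{t\,m^d}{18L^2}\ \geq\ \frac{n\,2^{\lambda/2}}{36L^3\,64^L}\ \geq\ \frac{n\sqrt Q}{k^{13}}\ \geq\ n\,Q^{0.37}\ \geq\ n^{1+c\e}.$$
In the second inequality we used $2^\lambda\geq Q/2$, $36\sqrt2\leq k^2$, $L\leq k$ and $64^L\leq k^8$. This proves both theorems.\qed

\begin{proof}[Proof of Corollary~\ref{cor:main}]
For {\bf (1)}, the case $q=2$ is bipartiteness testing~\cite{FKMSZ05}. For $q\geq3$, apply Theorem~\ref{thm:three} with clique size $\max\{k,16\}$. For {\bf (2)}, apply Theorem~\ref{thm:three} with $\log k=\lfloor\sqrt{c\log n/\log\log n}\rfloor$. For {\bf (3)}, apply Theorem~\ref{thm:five} with $k=\lfloor n^{c/(\log\log n\cdot(\log^*n)^2)}\rfloor$. In the last two cases, for large $n$, we have $16\leq k\leq n^{c\e}$. The space is then at least $nk$, which exceeds $n\log^{O(1)}n$.
\end{proof}

\appendix

\section{Proof of Lemma~\ref{lm:code}}\label{app:code}

This is the Gilbert--Varshamov argument. A uniformly random word in $[6K]^{K\lambda}$ agrees with a given word in more than $\lambda$ positions with probability at most
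$$\binom{K\lambda}{\lambda+1}(6K)^{-(\lambda+1)}\leq(e/6)^{\lambda+1}\leq2^{-\lambda}.$$
Choosing words greedily, we obtain $2^\lambda$ words, any two of which agree in at most $\lambda$ positions. Replace each letter by the corresponding standard basis vector in $\bool^{6K}$. The resulting vectors have weight $K\lambda$, and the dot product of two of them is the number of positions in which the words agree.\qed

\section{Proof of Lemma~\ref{lm:marks}}\label{app:marks}

Call a coloring $f$ of the increasing sequences of length $a$ \emph{proper} if $f(p_1,\ldots,p_a)\neq f(p_2,\ldots,p_{a+1})$ for all $p_1<\ldots<p_{a+1}$. For $a=1$, the identity is a proper coloring with $L$ colors.

We apply the reduction of Cole and Vishkin~\cite{CV86}. Let $f$ be a proper coloring for length $a$ with $N$ colors, written in binary. Color $(p_1,\ldots,p_{a+1})$ by the pair $(j,\xi)$, where $j$ is the first bit position at which $f(p_1,\ldots,p_a)$ and $f(p_2,\ldots,p_{a+1})$ differ, and $\xi$ is the $j$-th bit of $f(p_1,\ldots,p_a)$. If $(p_1,\ldots,p_{a+1})$ and $(p_2,\ldots,p_{a+2})$ receive the same $j$, then they receive different $\xi$. So the new coloring is proper, and it has at most $2\lceil\log N\rceil$ colors. After $O(\log^*L)$ steps we obtain a proper coloring $f$ with values in $[6]$, for some length $a=O(\log^*L)$.

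Let $r=a+2$. Mark $(p_1,\ldots,p_r)$ if $f(p_2,\ldots,p_{a+1})$ is larger than both $f(p_1,\ldots,p_a)$ and $f(p_3,\ldots,p_{a+2})$. Two adjacent terms of a sequence cannot both be strict local maxima, which gives {\bf (1)}.

For {\bf (2)}, take a free sequence and list the colors of its blocks of $a$ consecutive entries, in order. Adjacent colors in this list are distinct, and no interior color is a local maximum. The list therefore strictly decreases and then strictly increases, so it has at most $11$ terms. Hence the sequence has length at most $a+10=r+8$.\qed

\end{document}
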